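\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\title{An Asymptotic K\H{o}nig Theorem for Hypergraphs\\ via Local Profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study edge colorings of hypergraphs with edges of bounded size and
arbitrary multiplicity. K\H{o}nig's theorem colors a bipartite multigraph
of maximum degree $\Delta$ with $\Delta$ colors. A $k$-partite hypergraph
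can need $(k-1)\Delta$ colors. F\"uredi proved in 1981 that it always has
one matching of the size that such a coloring would guarantee. The best
known bound for a whole coloring is $(k-1+1/k+o(1))\Delta$, from the recent
proof of the Alon--Kim conjecture.

We close this gap: \emph{every $k$-partite hypergraph has chromatic index
at most $(k-1+o(1))\Delta$}. The coefficient is optimal whenever $k-1$ is a
prime power. For $k\ge3$, it suffices to exclude a projective plane of
order $k-1$, which gives the asymptotic coloring version of F\"uredi's
theorem. More generally, if $t\ge3$ and no $t+1$ vertices have codegree
linear in $\Delta$, then $(t-1+o(1))\Delta$ colors suffice unless the
$t$-sets of linear codegree contain a projective plane. Hence the
Alon--Kim coefficient $t-1+1/t$ is optimal if and only if a projective
plane of order $t-1$ exists.

The proof adapts the profile-and-coupling method of Gajjala and Khan. Its
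new ingredient is a rounding of fractional matchings that has bounded
range of dependence and a guarantee at every edge.
\end{abstract}

\section{Introduction}

A \emph{proper edge coloring} of a hypergraph $H$ gives different colors to
intersecting edges, and the \emph{chromatic index} $\chi'(H)$ is the least
number of colors in one. Our hypergraphs are finite, and their edges are
nonempty and may be repeated. The \emph{rank} is the largest edge size, and
$\Delta$ is the maximum degree. A hypergraph is \emph{$k$-partite} if its
vertices split into $k$ classes, each meeting every edge at most once. It
is \emph{$t$-simple} if any two edges, including two copies of one set,
share at most $t$ vertices.

For multigraphs, Shannon's theorem~\cite{Sh} gives $\chi'\le3\Delta/2$,
with the triangle as the extremal example. K\H{o}nig's theorem~\cite{Ko}
lowers the coefficient to one in the bipartite case. In rank $k$, the
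role of the triangle passes to the \emph{projective plane of order $k-1$}.
This has $k^2-k+1$ points and equally many lines of size $k$, with exactly
one line through any two points. Repeating its lines forces
$(k-1+1/k)\Delta$ colors.

In 1981, F\"uredi~\cite{Fu} proved that a hypergraph of rank $k\ge3$
containing no such plane has a matching with at least
$|E|/((k-1)\Delta)$ edges. This includes all $k$-partite hypergraphs.
F\"uredi, Kahn, and Seymour~\cite{FKS} bounded the \emph{fractional}
chromatic index in rank $k$ by $(k-1+1/k)\Delta$. The work of Chan and
Lau~\cite{CL} gives the fractional bound $(k-1)\Delta$ in the $k$-partite
case.

Integral colorings have been harder to obtain. In 1997, Alon and
Kim~\cite{AK} conjectured that $k$-uniform $t$-simple hypergraphs satisfy
$\chi'\le(t-1+1/t+o(1))\Delta$. They showed that this would be tight when a
plane of order $t-1$ exists. The case $t=1$ is the Pippenger--Spencer
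theorem~\cite{PS}. Frederickson, Hao, and Kelly~\cite{FHK} obtained
$2.6791\Delta$ in rank three, and Qiao, Lu, and Song~\cite{QLS} recently
proved the conjecture.

This leaves the K\H{o}nig side of the theory. Does F\"uredi's coefficient
$k-1$ hold for colorings of $k$-partite, or plane-free, hypergraphs? Is the
Alon--Kim coefficient correct when the plane does not exist? To our
knowledge, both questions were open. For tripartite hypergraphs, the
optimal coefficient was known only to lie between $2$ and $7/3$.

\subsection{Our contributions}

We answer the first question affirmatively in the asymptotic sense, and
the second negatively.

\begin{theorem}\label{thm:main}
Fix $k\ge t\ge3$. Hypergraphs of rank at most $k$ satisfy the following
bounds as $\Delta\to\infty$, uniformly in the number of vertices and the
multiplicities.
\begin{center}\normalfont
\begin{tabular}{@{}ll@{}}
\toprule
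Hypergraph class & Upper bound for $\chi'$\\
\midrule
$k$-partite & $(k-1+o(1))\Delta$\\
Containing no projective plane of order $k-1$ & $(k-1+o(1))\Delta$\\
$t$-simple and $k$-partite, with $k\le t^2-t$ & $(t-1+o(1))\Delta$\\
$t$-simple, when no plane of order $t-1$ exists & $(t-1+o(1))\Delta$\\
\bottomrule
\end{tabular}
\end{center}
The first two coefficients are optimal when $k-1$ is a prime power, and
the third is optimal when $t-1$ is a prime power.
\end{theorem}

\paragraph{Projective planes are the only obstruction.}
All four bounds follow from one structural statement. Given $\delta$ and
$D$, call a nonempty vertex set \emph{heavy} if more than $\delta D$ edges
contain it.

\begin{theorem}\label{thm:structure}
For $k\ge t\ge2$ and $\eps>0$, there are $\delta>0$ and $D_0$ with the
following property. Let $D\ge D_0$, and let $H$ have rank at most $k$,
maximum degree at most $D$, and no heavy set of size $t+1$.
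\begin{enumerate}
\item[(a)] If $t\ge3$ and the heavy $t$-sets contain no projective plane of
order $t-1$, then $\chi'(H)\le(t-1+\eps)D$.
\item[(b)] In every case, $\chi'(H)\le(t-1+1/t+\eps)D$.
\end{enumerate}
\end{theorem}

Part (a) is our main result. Part (b) is a strengthening of the Alon--Kim
conjecture proposed by Kahn (see~\cite{AK,KKKMO}), whose $t$-simple case is
the theorem of~\cite{QLS}. We include it because it needs no further work.
Our proofs do not use~\cite{QLS}.

\paragraph{From bin profiles to matching profiles.}
For weighted edge coloring, Gajjala and Khan~\cite{GK} let each vertex draw
a \emph{profile} of slots for each color. They couple the slots at the two
ends of an edge, divide by the profile probabilities to preserve its total
mass, and choose whole edges by hypergraph matching. We use this scheme,
including their device of giving every profile a small positive
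probability.

In their setting, different vertices draw their profiles independently.
Our slots are overlapping sets of vertices, so a profile must be a matching
in a possibly enormous connected hypergraph. The main work is to choose
this matching with the right marginals while keeping distant slots
independent (Theorem~\ref{thm:profiles}).

\subsection{Related results}

Kahn~\cite{Ka} proved that the chromatic index of a multigraph is
asymptotic to its fractional value. Kahn and Kayll~\cite{KK} separated
heavy from light pairs in hypergraphs with small triple codegrees. Both
arguments rely on correlation decay for matchings in graphs. Local
algorithms supply independence in the work of Behnezhad, Derakhshan, and
Hajiaghayi on stochastic matching~\cite{BDH}.

Our profile construction borrows several ideas: the peeling order of Chan
and Lau~\cite{CL}, a random walk in the style of Lovett and
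Meka~\cite{LM}, and Baker's shifting~\cite{Ba}. Its height function is a
least fixed point, as in Lipschitz percolation~\cite{Lip}. Bousquet,
Esperet, and Pirot~\cite{BEP} used random deletions to localize a
fractional Brooks bound, and we do the same.

\section{A Weighted Form of F\"uredi's Theorem}\label{sec:fractional}

We start with the fractional problem. The arguments here follow
\cite{Fu,FKS,CL}, and we give them in the form needed later.

A \emph{fractional matching} of $G$ is a vector $y\ge0$ on its edges whose
\emph{load} $\sum_{e\ni v}y_e$ is at most one at every vertex $v$. We say
that $G$ has \emph{gap at most $\lambda$} if, for every fractional matching
$y$, some random matching contains each edge $e$ with probability
$y_e/\lambda$. Subhypergraphs inherit this property. For an edge set $F$
and $e\in F$, write
\[
 s_F(e)=\sum_{f\in F,\ f\cap e\ne\varnothing}y_f ,
\]
where the sum includes $e$ itself.

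\begin{lemma}\label{lem:insert}
Let $y$ be a fractional matching on a set $F$ of edges of size at most $t$.
\begin{enumerate}
\item[(a)] Suppose that $v$ lies in at least one and at most $t-1$ edges of
$F$. If $e$ is one of largest weight among them, then $s_F(e)\le t-1$.
\item[(b)] Suppose that $s_F(e)\le\lambda$, and let $M\subseteq F\setminus\{e\}$
be a random matching with $\Prb(f\in M)\le y_f/\lambda$ for all $f$. Then
$e$ is disjoint from $M$ with some probability $p\ge y_e/\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), the edges at $v$ weigh at most $(t-1)y_e$. Each other vertex of $e$
contributes at most $1-y_e$ more. In (b), the union bound gives
$1-p\le(s_F(e)-y_e)/\lambda$.
\end{proof}

In situation (b), with $y_e>0$, we \emph{insert} $e$ as follows. Whenever it
is disjoint from $M$, add it with probability $y_e/(\lambda p)$. Its
marginal becomes exactly $y_e/\lambda$, and the other marginals do not
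change.

\begin{proposition}\label{prop:gap}
A hypergraph $G$ of rank at most $t$, where $t\ge2$, has gap at most
$t-1+1/t$. If $t\ge3$ and $G$ contains no projective plane of order $t-1$,
then it has gap at most $t-1$.
\end{proposition}
\begin{proof}
Use induction on the number of edges. By convexity, assume that $y$ is an
extreme point of the fractional matching polytope. By induction, assume
that $y>0$ and that $G$ is connected, without isolated vertices. If some
vertex has degree at most $t-1$, remove its edge of largest weight, apply
induction, and insert that edge by Lemma~\ref{lem:insert}.

Otherwise all degrees are at least $t$. The vertices of load one give
$|E|$ independent equations for $y$. Thus
\[
 t|V|\le\sum_e|e|\le t|E|\le t|V|.
\]
Equality shows that $G$ is $t$-uniform and $t$-regular, that all loads are
one, and that its incidence matrix is invertible. Therefore $y_e=1/t$ for
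every $e$.

The line graph has maximum degree at most $t(t-1)$. A uniformly chosen
class of a $(t^2-t+1)$-coloring proves the first assertion. For $t\ge3$,
Brooks' theorem supplies a $t(t-1)$-coloring, and hence the second
assertion, unless the line graph is complete on $t^2-t+1$ vertices. In that
case any two edges meet exactly once, and $|V|=t^2-t+1$. The edges then
cover $|E|\binom t2=\binom{|V|}2$ distinct pairs, so $G$ is a projective
plane of order $t-1$.
\end{proof}

\section{Bounded Rank: From Local Profiles to Colorings}\label{sec:overview}

We show that any bound of at least $t-1$ on the gap of the heavy sets
carries over to the chromatic index.

\begin{theorem}[Transfer theorem]\label{thm:transfer}
For $k\ge t\ge2$ and $0<\eps\le1/20$, there are $\delta>0$ and $D_0$ with
the following property. Let $D\ge D_0$ and $t-1\le\lambda\le t$. Let $H$
have rank at most $k$ and maximum degree at most $D$. If the heavy sets
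form a hypergraph of rank at most $t$ and gap at most $\lambda$, then
$\chi'(H)\le(1+14\eps)\lambda D$.
\end{theorem}

\paragraph{Why the theorem implies the main bounds.}
Subsets of heavy sets are heavy. Hence Theorem~\ref{thm:structure} follows
from Proposition~\ref{prop:gap} and Theorem~\ref{thm:transfer}, after
rescaling $\eps$.

For Theorem~\ref{thm:main}, put $D=\Delta$. In the first two rows take
$t=k$; the heavy $k$-sets are then edges of $H$. In the last two rows,
every $(t+1)$-set lies in at most one edge, so it is not heavy when
$D\ge1/\delta$. Finally, any two points of a plane of heavy $t$-sets lie in
a common edge. In a partite hypergraph, such a plane therefore needs
$t^2-t+1$ vertex classes, more than the first and third rows allow. In the
other two rows it is excluded by hypothesis. Thus
Theorem~\ref{thm:structure}(a) applies in all four rows.

\paragraph{Proof overview.}
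There are three stages. We cut each edge into \emph{pieces} that are far
apart in an auxiliary graph of bounded degree. For each color, we then draw
a \emph{profile}, which is a family of disjoint pieces. An edge may use a
color only if all its pieces belong to that profile. Lastly, a hypergraph
matching assigns the colors so that no piece receives the same color twice.

\subsection{Choosing a profile with bounded dependence}

Give each edge of a hypergraph $G$ an independent random \emph{seed}. A
random vector indexed by $E(G)$, or a random edge set, is
\emph{$R$-local} if its value at $e$ is a function of the seeds within
distance $R$ of $e$ in the line graph. That function may depend on the
whole deterministic input.

\begin{theorem}[Local profiles]\label{thm:profiles}
For integers $t\ge2$ and $d,L\ge1$ and a real $0<\eta<1$, there is $R$ with
the following property. Let $G$ have rank at most $t$, maximum degree at
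most $d$, and gap at most $\lambda$, where $\lambda\ge t-1$. For every
fractional matching $y$, there are a map $\ell:E(G)\to\mathbb Z_L$ and
$R$-local random matchings $M_j$, $j\in\mathbb Z_L$, such that
\[
 \Prb(e\in M_j)\ge\frac{y_e}{\lambda}-\eta
 \qquad\text{whenever }j\ne\ell(e).
\]
\end{theorem}

The proof of Proposition~\ref{prop:gap} is not local, for three reasons. It
uses an extreme point, it removes edges in arbitrarily long chains, and it
applies Brooks' theorem to components of any size. We replace the extreme
point by a local random walk. We break the chains along level sets of a
height function, and $\ell(e)$ records the one choice of levels that
sacrifices $e$. In large components of maximum degree $t$, a few random
deletions take the place of Brooks' theorem. Appendix~\ref{app:profiles}
gives the proof.

\subsection{Coupling the pieces of an edge}

Suppose that $P$ is a piece of $n_P$ edges. We put it in the profile with
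probability $p(P)$ roughly at least $n_P/(\lambda D)$, and give an edge $e$
the mass
\[
 \prod_{P\text{ a piece of }e}\frac{\one[P\text{ is in the profile}]}{p(P)}.
\]
Independence of the pieces makes the expectation of this mass one. A piece
in the profile receives total mass about $n_P/p(P)$, which is at most about
$\lambda D$. This leads to the next statement, proved in
Appendix~\ref{app:rounding}.

\begin{proposition}[Local-to-global rounding]\label{prop:scale}
For $k\ge t\ge2$, $d\ge1$, and $0<\eps\le1/20$, there are $R\ge2$,
$\delta>0$, and $D_0$ with the following property. Let $D\ge D_0$ and
$t-1\le\lambda\le t$. Let $H$ have rank at most $k$ and maximum degree at
most $D$, and let $\Gamma$ be a graph on $V(H)$ of maximum degree at most
$d$. Suppose that every edge is partitioned into cliques of $\Gamma$, its
pieces, so that:
\begin{enumerate}
\item[(i)] two vertices in different pieces of an edge are at distance
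greater than $R$ in $\Gamma$ and lie together in at most $\delta D$ edges;
\item[(ii)] the sets that are pieces of more than $\delta D$ edges form a
hypergraph of rank at most $t$ and gap at most $\lambda$.
\end{enumerate}
Then $\chi'(H)\le(1+9\eps)\lambda D$.
\end{proposition}

\subsection{Cutting edges into pieces}

One graph $\Gamma$ need not suit all edges. We construct many candidates,
almost all of which suit any given edge.

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Put $J=\lceil k^2/\eps\rceil$ and $d_0=1$, and let $\Gamma_0$ be the
edgeless graph on $V(H)$. For $0\le i<J$, let $R_i,\delta_i$ be the
constants of Proposition~\ref{prop:scale} for $d=d_i$. Join two distinct
vertices in $\Gamma_{i+1}$ if their distance in $\Gamma_i$ is at most
$R_i$, or if more than $\delta_iD/J$ edges contain both. Then
$\Gamma_i\subseteq\Gamma_{i+1}$, and $\Gamma_{i+1}$ has maximum degree at
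most
\[
 d_{i+1}:=(d_i+1)^{R_i}+\lceil kJ/\delta_i\rceil.
\]
These constants do not depend on $H$ or $D$. Set
$\delta=\min_i\delta_i/J$.

Call $i$ \emph{good} for $e$ if $\Gamma_i$ and $\Gamma_{i+1}$ induce the
same graph on $e$. Each pair of vertices becomes adjacent at most once, so
at least $J-k^2\ge(1-\eps)J$ indices are good. Assign each edge
independently to a uniformly random good index, and let $H_i$ consist of
the edges assigned to $i$.

Every degree in $H_i$ has mean at most $(1+2\eps)D/J$. By Chernoff's bound,
it exceeds $D':=(1+3\eps)D/J$ with probability $e^{-\Omega(D)}$. Each such
event shares variables with at most $kDJ$ others. For large $D$, the
Lov\'asz local lemma gives an assignment with $\Delta(H_i)\le D'$ for all
$i$.

Let $e\in H_i$. Since $R_i\ge2$, two vertices of $e$ with a common
neighbor in $\Gamma_i$ are adjacent in $\Gamma_{i+1}$, and hence in
$\Gamma_i$. The components of $\Gamma_i[e]$ are therefore cliques, and we
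take them as the pieces of $e$. Vertices in different pieces are
nonadjacent in $\Gamma_{i+1}$, which gives (i) with parameters
$R_i,\delta_i,D'$. A piece of more than $\delta_iD'\ge\delta D$ edges is
heavy in $H$, which gives (ii).

Apply Proposition~\ref{prop:scale} to each $H_i$ with its own palette. The
number of colors is at most
$J(1+9\eps)\lambda D'\le(1+14\eps)\lambda D$.
\end{proof}

\section{Lower Bounds and the Alon--Kim Coefficient}\label{sec:lower}

The following standard construction proves the optimality claims in
Theorem~\ref{thm:main}. For its first two rows, take $t=k$.

\begin{proposition}
Let $k\ge t\ge3$, and suppose that a projective plane of order $t-1$
exists. There are $k$-partite, $k$-uniform, $t$-simple hypergraphs of
arbitrarily large maximum degree with $\chi'=(t-1)\Delta$.
\end{proposition}
\begin{proof}
Delete one point and the $t$ lines through it. Those lines divide the other
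points into $t$ classes. Each of the $(t-1)^2$ remaining lines meets every
class once, and each remaining point lies on $t-1$ of them. Take $m$ copies
of every remaining line, and add $k-t$ private vertices to each copy. Then
$\Delta=(t-1)m$, and the $(t-1)^2m$ edges intersect pairwise.
\end{proof}

Let $c(k,t)$ be the least $c$ for which $k$-uniform $t$-simple hypergraphs
satisfy $\chi'\le(c+o(1))\Delta$.

\begin{corollary}
Let $k\ge t\ge3$. If a projective plane of order $t-1$ exists, then
$c(k,t)=t-1+1/t$. Otherwise $c(k,t)\le t-1$.
\end{corollary}
\begin{proof}
Theorem~\ref{thm:structure} gives both upper bounds. The lower bound is the
example of~\cite{AK}: repeat and pad all lines of the plane as above. This
gives $(t^2-t+1)m$ pairwise intersecting edges, with $\Delta=tm$.
\end{proof}

There is no plane of order six~\cite{BR}, so $c(k,7)\le6$, whereas the
Alon--Kim bound is $6+1/7$. The Bruck--Ryser theorem gives infinitely many
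such values of $t$. We do not determine $c(k,t)$ for these values. We also
leave open whether the $o(1)$ term can be removed for $k$-partite
hypergraphs, and whether Theorem~\ref{thm:structure}(a) holds for list
colorings.

\section*{AI Methodology}
An AI system chose the problem, developed the proofs, and wrote the text.
The proofs have not been formally verified.

\begin{thebibliography}{99}\small
\bibitem{AK} N. Alon and J. H. Kim. On the degree, size, and chromatic index of a uniform hypergraph. \emph{J. Combin. Theory Ser. A} 77 (1997).
\bibitem{Ba} B. S. Baker. Approximation algorithms for NP-complete problems on planar graphs. \emph{J. ACM} 41 (1994).
\bibitem{BF} J. Beck and T. Fiala. ``Integer-making'' theorems. \emph{Discrete Appl. Math.} 3 (1981).
\bibitem{BDH} S. Behnezhad, M. Derakhshan, and M. Hajiaghayi. Stochastic matching with few queries: $(1-\eps)$ approximation. \emph{STOC} 2020.
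\bibitem{BEP} N. Bousquet, L. Esperet, and F. Pirot. Distributed algorithms for fractional coloring. \emph{SIROCCO} 2021.
\bibitem{BR} R. H. Bruck and H. J. Ryser. The nonexistence of certain finite projective planes. \emph{Canad. J. Math.} 1 (1949).
\bibitem{CL} Y. H. Chan and L. C. Lau. On linear and semidefinite programming relaxations for hypergraph matching. \emph{Math. Program.} 135 (2012).
\bibitem{DP} M. Delcourt and L. Postle. Finding an almost perfect matching in a hypergraph avoiding forbidden submatchings. arXiv:2204.08981.
\bibitem{Lip} N. Dirr, P. Dondl, G. Grimmett, A. Holroyd, and M. Scheutzow. Lipschitz percolation. \emph{Electron. Commun. Probab.} 15 (2010).
\bibitem{FHK} S. Frederickson, Y. Hao, and T. Kelly. Improved bounds for the chromatic index of $k$-uniform hypergraphs. arXiv:2607.03573.
\bibitem{Fu} Z. F\"uredi. Maximum degree and fractional matchings in uniform hypergraphs. \emph{Combinatorica} 1 (1981).
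\bibitem{FKS} Z. F\"uredi, J. Kahn, and P. D. Seymour. On the fractional matching polytope of a hypergraph. \emph{Combinatorica} 13 (1993).
\bibitem{GK} R. Gajjala and A. Khan. Asymptotically optimal weighted edge colorings via local bin packing. arXiv:2611.03190.
\bibitem{Ka} J. Kahn. Asymptotics of the chromatic index for multigraphs. \emph{J. Combin. Theory Ser. B} 68 (1996).
\bibitem{KK} J. Kahn and P. M. Kayll. Fractional v.\ integral covers in hypergraphs of bounded edge size. \emph{J. Combin. Theory Ser. A} 78 (1997).
\bibitem{KKKMO} D. Y. Kang, T. Kelly, D. K\"uhn, A. Methuku, and D. Osthus. Graph and hypergraph colouring via nibble methods: a survey. arXiv:2106.13733.
\bibitem{Ko} D. K\H{o}nig. \"Uber Graphen und ihre Anwendung auf Determinantentheorie und Mengenlehre. \emph{Math. Ann.} 77 (1916).
\bibitem{LM} S. Lovett and R. Meka. Constructive discrepancy minimization by walking on the edges. \emph{SIAM J. Comput.} 44 (2015).
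\bibitem{PS} N. Pippenger and J. Spencer. Asymptotic behavior of the chromatic index for hypergraphs. \emph{J. Combin. Theory Ser. A} 51 (1989).
\bibitem{QLS} C. Qiao, Z. Lu, and H. Song. The proof of the Alon--Kim conjecture. arXiv:2611.13698.
\bibitem{Sh} C. E. Shannon. A theorem on coloring the lines of a network. \emph{J. Math. Phys.} 28 (1949).
\end{thebibliography}

\appendix

\section{Preliminaries}

Apart from Brooks' theorem, the local lemma, and standard tail bounds, we
use two external results. A hypergraph is \emph{bipartite with parts $A,B$}
if its vertex set is the disjoint union of $A$ and $B$ and every edge has
exactly one vertex in $A$.

\begin{proposition}[Delcourt--Postle~\cite{DP}, without forbidden configurations]\label{prop:DP}
For $r\ge2$ there is $a>0$ such that the following holds for all large $D$.
Consider a bipartite hypergraph of rank at most $r$, possibly with repeated
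edges. Suppose that degrees in $A$ are at least $(1+D^{-a})D$, degrees in
$B$ are at most $D$, and any two vertices lie in at most $D^{1/2}$ edges.
Then some matching covers $A$.
\end{proposition}

\begin{proposition}[Beck--Fiala~\cite{BF}]\label{prop:BF}
Consider finitely many sums of coordinates of a real vector, with each
coordinate appearing in at most $q$ sums. Each coordinate can be rounded to
its floor or ceiling so that every sum changes by at most $q$.
\end{proposition}

\begin{lemma}\label{lem:match}
For $r\ge2$ and $\eps>0$ there is $\sigma>0$ with the following property.
Give nonnegative weights to the edges of a bipartite hypergraph of rank at
most $r$. Suppose that the total weight is at least $1+\eps$ at each vertex
of $A$, at most one at each vertex of $B$, and at most $\sigma$ on the
edges through any two vertices. Then some matching of positive-weight
edges covers $A$.
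\end{lemma}
\begin{proof}
Take a large integer $m$ and put $\sigma=1/m$. Multiply the weights by $m$,
and apply Proposition~\ref{prop:BF} to all vertex sums and pair sums, with
$q=r^2$. Use the resulting integers as multiplicities. Degrees in $A$ are
at least $(1+\eps)m-r^2$, degrees in $B$ are at most $m+r^2$, and any two
vertices lie in at most $1+r^2$ edges. Proposition~\ref{prop:DP} applies
with $D=m+r^2$.
\end{proof}

\section{Constructing the Local Profiles}\label{app:profiles}

Throughout this appendix, $G=(V,E)$ has rank at most $t$ and maximum degree
at most $d$. Put $b=td$. Every edge meets at most $b$ edges, including
itself. Distances are measured in the line graph, and $V(F)$ is the set of
vertices covered by $F\subseteq E$.

\subsection{A Local Substitute for an Extreme Point}

\begin{lemma}\label{lem:walk}
For $0<\alpha<1$ there is $R=R(t,d,\alpha)$ with the following property.
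For every fractional matching $y$ of $G$, there is an $R$-local random
fractional matching $Y$ with $\E Y_e\ge y_e-\alpha$ for all $e$ and, in
every outcome,
\begin{equation}\label{eq:sparse}
 |V(F)|\ge(1-\alpha)|F|\qquad\text{for all }F\subseteq\supp Y.
\end{equation}
\end{lemma}
\begin{proof}
Set
\[
 \beta=\frac\alpha4,\quad K=\frac2{\alpha\beta^2},\quad
 m=\left\lceil\frac{(K+1)bt}{\beta^4}\right\rceil,\quad
 \gamma=\beta b^{-m},\quad T=\left\lceil\frac K{\gamma^2}\right\rceil.
\]
Then $K\le\gamma^2T\le K+1$.

\textit{An approximate projection.}
Let $A$ be the $V\times E$ incidence matrix. Its row sums are at most $d$
and its column sums are at most $t$, so $\|A\|^2\le b$. For $S\subseteq E$,
let $I_S$ be the coordinate projection onto $S$, and define
\[
 C_S=\bigl(I_S-b^{-1}I_SA^{\mathsf T}AI_S\bigr)^m.
\]
This symmetric matrix vanishes outside $S\times S$ and has eigenvalues in
$[0,1]$. It fixes every vector $z$ supported on $S$ with $Az=0$. Moreover,
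\begin{equation}\label{eq:norm}
 \|AC_S\|^2\le b\max_{0\le x\le1}x(1-x)^{2m}\le b/m.
\end{equation}
Row $e$ of $C_S$ is supported within distance $m$ of $e$, and depends only
on the part of $S$ within that distance. It thus has at most $b^m$ nonzero
entries, each of absolute value at most one.

\textit{The walk.}
Let $g_0,\ldots,g_{T-1}\in\{-1,1\}^E$ have independent uniform entries,
with the entries at $e$ read from the seed of $e$. Starting from $X^0=y$,
put
\[
 S_i=\{e:X^i_e\ge\beta\},\qquad C_i=C_{S_i},\qquad
 X^{i+1}=X^i+\gamma C_ig_i.
\]
A coordinate moves by at most $\beta$ in one step, and it stops forever
once it is below $\beta$. Hence $X^i\ge0$ and $S_{i+1}\subseteq S_i$. By
induction, $X^i$ is $im$-local.

The process is a martingale. By~\eqref{eq:norm}, the load of $X^T$ at any
vertex has variance at most $\gamma^2Tb/m\le\beta^4/t$, and its mean is at
most one. Since $X_e^T$ is at most the load at a vertex of $e$,
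\begin{equation}\label{eq:energy}
 y_e^2+\gamma^2\sum_{i<T}\E\bigl[(C_i^2)_{ee}\bigr]
 =\E\bigl[(X^T_e)^2\bigr]\le2.
\end{equation}
Call $e$ \emph{pinned} if $(C_i^2)_{ee}\le\alpha$ for some $i<T$. By
\eqref{eq:energy} and Markov's inequality, $e$ fails to be pinned with
probability at most $2/(\alpha K)=\beta^2$. By Chebyshev's inequality, some
vertex of $e$ has final load above $1+\beta$ with probability at most
$\beta^2$.

Keep $e$ if $X_e^T\ge\beta$, it is pinned, and all its vertices have final
load at most $1+\beta$. Put $Y_e=X_e^T/(1+\beta)$ for kept edges and
$Y_e=0$ for the others. This is a $(Tm+1)$-local fractional matching. By
Cauchy--Schwarz and~\eqref{eq:energy},
\[
 \E\bigl[X_e^T\one[e\text{ is not kept}]\bigr]
 \le\beta+\sqrt{2\cdot2\beta^2}=3\beta.
\]
Therefore $\E Y_e\ge(y_e-3\beta)/(1+\beta)\ge y_e-\alpha$.

\textit{Sparsity.}
Fix an outcome and $F\subseteq\supp Y$. Let $Q$ be the orthogonal
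projection onto the vectors $z$ supported on $F$ with $Az=0$. Its trace is
at least $|F|-|V(F)|$. For every $i<T$ we have $F\subseteq S_i$, so
$Q=C_iQC_i\preceq C_i^2$. Every $e\in F$ is pinned, and hence
$Q_{ee}\le\alpha$. Summing over $F$ proves~\eqref{eq:sparse}.
\end{proof}

\subsection{Peeling}

Fix an outcome $Y$ of Lemma~\ref{lem:walk}, and compute $s_F$ with the
weights $Y$. For $F\subseteq\supp Y$, one round of \emph{peeling} leaves
\[
 \Phi(F)=\{e\in F:s_F(e)>t-1\}.
\]
Let $B(F)$ consist of the edges of $F$ that contain a vertex of degree
greater than $t$ in $F$. Both $\Phi$ and $B$ are monotone under inclusion.

\begin{lemma}\label{lem:peel}
For $F\subseteq\supp Y$ and every integer $r\ge1$,
\[
 |B(\Phi^r(F))|\le2t^3(\alpha+1/r)|F|.
\]
\end{lemma}
\begin{proof}
Choose $0\le i<r$ so that peeling $F'=\Phi^i(F)$ once removes at most
$|F|/r$ edges. By Lemma~\ref{lem:insert}(a), every vertex of $V(F')$ with
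degree below $t$ lies in a removed edge. There are thus at most $t|F|/r$
such vertices. By~\eqref{eq:sparse},
\[
 \sum_{v\in V(F')}(\deg_{F'}v-t)\le t|F'|-t|V(F')|\le t\alpha|F|.
\]
The positive terms in this sum therefore total at most
$(t\alpha+t^2/r)|F|$. A degree $x>t$ satisfies $x\le(t+1)(x-t)$, so
$|B(F')|\le(t+1)(t\alpha+t^2/r)|F|$. Finally,
$B(\Phi^r(F))\subseteq B(F')$.
\end{proof}

\subsection{From an Average Bound to a Bound at Every Edge}

Lemma~\ref{lem:peel} limits the number of exceptional edges, but they could
fill an entire region of $G$. The next lemma uses monotonicity to divide
$G$ into layers with no exceptions.

\begin{lemma}\label{lem:height}
Let $L\ge1$ be an integer. Let $\kappa:2^E\to2^E$ be monotone, and suppose
that $|\kappa(U)|\le\theta|U|$ for all $U$, where $\theta=(2b)^{-L}/8$.
There is $h:E\to\mathbb Z_{\ge0}$ such that $|h(e)-h(f)|\le1$ whenever $e$
meets $f$, and
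\[
 \kappa(\{h\ge i\})\subseteq\{h\ge i+L\}\qquad\text{for all integers }i\ge0.
\]
\end{lemma}
\begin{proof}
Start with $h_0=0$. Let $h_{n+1}(e)$ be the maximum of zero and all numbers
\[
 i+L-\dist(e,f),\qquad i\ge0,\quad f\in\kappa(\{h_n\ge i\}).
\]
Only finitely many $i$ contribute, because $\kappa(\varnothing)=\varnothing$.
Each $h_n$ differs by at most one on intersecting edges. Monotonicity of
$\kappa$ gives $h_0\le h_1\le\cdots$.

Put $q=2b$ and $Z_n=\sum_eq^{h_n(e)}$. At most $b^s$ edges are at distance
$s$ from $f$, so $\sum_eq^{-\dist(e,f)}\le2$. Bounding each maximum by a
sum gives
\[
 Z_{n+1}\le|E|+2q^L\theta\sum_{i\ge0}q^i|\{h_n\ge i\}|
 \le|E|+4q^L\theta Z_n=|E|+Z_n/2.
\]
Thus $Z_n\le2|E|$ for all $n$, and the sequence stabilizes at some $h$.
Taking $e=f$ in the definition proves the required inclusion.
\end{proof}

\subsection{Proof of the Profile Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:profiles}]
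Put $\zeta=\eta/4$ and $\theta=(2b)^{-L}/8$. Choose $0<\alpha\le\zeta$ and
positive integers $r,s$ with
\[
 2t^3(\alpha+1/r)\le\theta\zeta,\qquad(1-\zeta)^s\le\zeta.
\]
Let $Y$ be the random vector of Lemma~\ref{lem:walk}.

\textit{Choose the layers.}
For a deterministic set $U\subseteq E$, define
\[
 \kappa(U)=\bigl\{e:\Prb\bigl(e\in B(\Phi^r(U\cap\supp Y))\bigr)>\zeta\bigr\}.
\]
This map is monotone, and $\kappa(U)\subseteq U$. Taking expectations in
Lemma~\ref{lem:peel} gives $|\kappa(U)|\le\theta|U|$. Let $h$ be supplied
by Lemma~\ref{lem:height}, and put
\[
 \ell(e)=h(e)\bmod L,\qquad U_j=\{e:\ell(e)\ne j\}.
\]
These objects depend on the distribution of $Y$, but not on its outcome.

We claim that $\kappa(U_j)=\varnothing$. An edge $e\in U_j$ belongs to a
layer $W=\{a<h<a+L\}$ with $a\equiv j\pmod L$. No edge of $W$ meets an edge
of $U_j\setminus W$, because their heights differ by at least two. Both
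$\Phi$ and $B$ therefore act on $W$ separately. If $e\in\kappa(U_j)$, then
\[
 e\in\kappa(W)\subseteq\kappa(\{h\ge i\}),\qquad i=\max\{a+1,0\}.
\]
This gives $h(e)\ge i+L>a+L$, a contradiction.

\textit{Reduce to small components.}
Fix $j$, and perform the following steps on $F=U_j\cap\supp Y$.
\begin{enumerate}
\item Peel $F$ for $r$ rounds. From the remaining set $\Phi^r(F)$,
\emph{discard} the edges of $B(\Phi^r(F))$. What is left is a set $F^*$ of
maximum degree at most $t$.
\item Call a component of $F^*$ \emph{small} if it has at most $s$ edges.
In the other components, mark each edge independently with probability
$\zeta$, and discard the marked edges.
\item Peel the unmarked edges of those components for $st$ rounds, and
discard any that remain.
\end{enumerate}
Every edge of $F$ is now peeled, discarded, or in a small component.

A given edge $e$ is discarded in Step~1 with probability at most $\zeta$,
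by the claim. The same bound is immediate for Step~2. For Step~3, condition
on $Y$, and suppose that $e$ lies in a component with more than $s$ edges.
Fix a connected set of $s$ edges in this component containing $e$. Except
with probability at most $\zeta$, one of them is marked.

Once an edge $f$ of this component is gone, every vertex of $f$ has
remaining degree at most $t-1$. By Lemma~\ref{lem:insert}(a), each later
round removes an edge at that vertex, as long as one is left. After $t-1$
rounds, all edges meeting $f$ are gone. Following a path of length less
than $s$ from the marked edge shows that $e$ is gone within $st$ rounds.
Thus $e$ is discarded in one of the three steps with total probability at
most $3\zeta$.

\textit{Build the matching.}
Condition on the randomness used for $Y$ and the marks. In each small
component, the gap hypothesis supplies a random matching with marginals
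$Y_e/\lambda$. Sample it with fresh randomness from the seed of the
component's first edge, in a fixed order of $E$.

Next insert the peeled edges by the rule following
Lemma~\ref{lem:insert}, with fresh randomness from each edge's own seed.
Take the rounds of Step~3 in reverse order, and then those of Step~1 in
reverse order. Within a round, process the classes of a fixed proper
$b$-coloring of the line graph one at a time.

Suppose that $e$ was peeled from the set $F'$. Every previously processed
edge meeting $e$ belongs to $F'$, and $s_{F'}(e)\le t-1\le\lambda$. The
insertion rule is therefore valid. We obtain a matching $M_j$ in which
every edge of $F$ that was not discarded has conditional probability
exactly $Y_e/\lambda$. Since $Y_e\le1$ and $\lambda\ge1$, every $e\in U_j$
satisfies
\[
 \Prb(e\in M_j)\ge\frac{y_e-\alpha-3\zeta}{\lambda}\ge\frac{y_e}\lambda-\eta.
\]

\textit{Check locality.}
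The status of an edge after Steps~1--3 is determined by $Y$ and the marks
within a bounded distance. So is the distribution used in a small
component. There are at most $(r+st)b$ insertion stages.

Suppose that all decisions before a stage are $R'$-local. The event that
$e$ is disjoint from the current matching is then determined by the seeds
within distance $R'+1$. Its conditional probability, given the randomness
for $Y$ and the marks, is a function of those same seeds. Hence the
decision at $e$ is local as well. By induction, $M_j$ is $R$-local for some
$R$ depending only on $t,d,L,\eta$.
\end{proof}

\section{Local-to-Global Rounding}\label{app:rounding}

\begin{proof}[Proof of Proposition~\ref{prop:scale}]
Let $\mathcal P$ be the set of nonempty cliques of $\Gamma$ with at most
$k$ vertices. A vertex belongs to at most $2^d$ of them, so each meets at
most $k2^d$ of them. Put
\[
 \eta=\frac\eps{k2^d},\qquad L=\lceil k/\eps\rceil,\qquad K=(2/\eta)^k.
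\]
We will choose $\delta\le\eta$ after $R$, and $D_0$ last.

\textit{Profiles.}
Let $n_P$ count the edges having $P$ as a piece. Then $y_P=n_P/D$ is a
fractional matching on $\mathcal P$. By (ii), the hypergraph
$G=\{P:y_P>\eta\}$ has rank at most $t$ and gap at most $\lambda$. Apply
Theorem~\ref{thm:profiles} to $G$, with degree bound $2^d$. This gives a
map $\ell$ and $\rho$-local matchings $M_j$, where the integer $\rho\ge1$
depends only on $k,t,d,\eps$. Extend $\ell$ arbitrarily to $\mathcal P$,
and set $R=2\rho$.

Fix $j\in\mathbb Z_L$. Independently of $M_j$, \emph{activate} each member
of $\mathcal P$ independently with probability $\eta$. The profile $\Pi$
consists of the activated cliques that meet no other activated clique,
together with the members of $M_j$ that meet no activated clique. Its
members are pairwise disjoint. For $j\ne\ell(P)$,
\begin{equation}\label{eq:marginal}
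 p(P):=\Prb(P\in\Pi)\ge(1-\eps)\bigl(\eta+\Prb(P\in M_j)\bigr)
 \ge(1-\eps)\max\{\eta,y_P/\lambda\}.
\end{equation}
This also covers $P\notin G$, since then $y_P\le\eta$.

Store the seed and activation coin of each clique at one of its vertices.
The event $P\in\Pi$ depends only on randomness stored within
$\Gamma$-distance $\rho$ of $P$. By (i), these events are mutually
independent for the pieces of one edge.

\textit{Coupling.}
Call an edge \emph{eligible} for $j$ if all its pieces $P$ have
$\ell(P)\ne j$. Every edge is eligible for at least $L-k\ge(1-\eps)L$
values of $j$. For eligible $e$, put
\[
 X_e=\prod_{P\text{ a piece of }e}\frac{\one[P\in\Pi]}{p(P)},
\]
and put $X_e=0$ otherwise. An eligible edge has $\E X_e=1$ and
$0\le X_e\le K$.

For $P$ with $\ell(P)\ne j$, define
\[
 W_P=\sum_{\substack{e\text{ eligible}\\P\text{ a piece of }e}}\
 \prod_{\substack{Q\text{ a piece of }e\\Q\ne P}}\frac{\one[Q\in\Pi]}{p(Q)}.
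\]
Each term has mean one and lies in $[0,K]$, so $\E W_P\le n_P$. The terms
for $e$ and $f$ are independent unless $f\setminus P$ has a vertex within
distance $R$ of $e\setminus P$. For fixed $e$, there are at most
$k(d+1)^R$ candidates for this vertex. By (i), each candidate belongs to
$f\setminus P$ for at most $\delta D$ edges $f$ having $P$ as a piece.
Hence
\[
 \operatorname{Var}W_P\le k(d+1)^RK^2\delta D^2.
\]

Call $P$ \emph{overloaded} if $W_P>n_P+\eps\eta D$. By Chebyshev's
inequality, this has probability at most $\eps/(kK)$ when $\delta$ is small
enough. Let $\widehat X_e$ be zero if $e$ has an overloaded piece, and
$X_e$ otherwise. Every eligible edge satisfies $\E\widehat X_e\ge1-\eps$.
By~\eqref{eq:marginal}, every $P\in\mathcal P$ satisfies, in every outcome,
\begin{equation}\label{eq:capacity}
 \sum_{e:\,P\text{ a piece of }e}\widehat X_e
 \le\Lambda:=\frac{(\lambda+\eps)D}{1-\eps}.
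\end{equation}
Indeed, the sum is zero if $\ell(P)=j$, if $P\notin\Pi$, or if $P$ is
overloaded. Otherwise it is at most
$W_P/p(P)\le(n_P+\eps\eta D)/p(P)$.

\textit{Serving every edge.}
Let $N$ be the least multiple of $L$ with $N\ge(1+5\eps)\Lambda$. For large
$D$, we have $N\le(1+9\eps)\lambda D$. Assign $N/L$ colors to each
$j\in\mathbb Z_L$. For every color $c$, run an independent copy of the
experiment for its value of $j$. Denote the results by $\Pi_c$ and
$\widehat X_{e,c}$.

The sum $\sum_c\widehat X_{e,c}$ has independent terms in $[0,K]$ and mean
at least $(1-2\eps)N$. By Hoeffding's inequality, it is below $(1-3\eps)N$
with probability at most $\exp(-2\eps^2N/K^2)=e^{-\Omega(D)}$.

This event depends only on randomness stored within $\Gamma$-distance
$\rho$ of the edges meeting $e$. That involves $O(D)$ vertices, and each
vertex is involved in $O(D^2)$ such events. The hidden constants depend
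only on $k,t,d,\eps$. For large $D$, the local lemma gives an outcome with
\begin{equation}\label{eq:demand}
 \sum_c\widehat X_{e,c}\ge(1-3\eps)N\ge(1+\eps)\Lambda
 \qquad\text{for every edge }e.
\end{equation}

\textit{Selecting the colors.}
Form a bipartite hypergraph whose part $A$ is $E(H)$, with repeated edges
treated as distinct. Its part $B$ consists of the \emph{slots} $(P,c)$ with
$P\in\Pi_c$. Whenever $\widehat X_{e,c}>0$, include the option
\[
 \{e\}\cup\{(P,c):P\text{ a piece of }e\}
\]
with weight $\widehat X_{e,c}/\Lambda$. The rank is at most $k+1$.

By~\eqref{eq:demand}, each element of $A$ has weight at least $1+\eps$.
By~\eqref{eq:capacity}, each slot has weight at most one. An element of $A$
and a slot share at most one option, whose weight is at most $K/D$. By (i),
two slots share at most $\delta D$ options, of total weight at most
$K\delta$.

Let $\sigma$ be the constant of Lemma~\ref{lem:match} for rank $k+1$, and
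require $\delta\le\sigma/K$ and $D_0\ge K/\sigma$. The lemma gives disjoint
options covering $A$. Give each edge the color of its option.

Suppose that two distinct edges of color $c$ share a vertex. Their pieces
containing that vertex both belong to $\Pi_c$. The members of $\Pi_c$ are
disjoint, so these pieces coincide. The two options then share a slot,
which is impossible. The coloring is therefore proper, and it uses at most
$N\le(1+9\eps)\lambda D$ colors.
\end{proof}

\end{document}
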